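\documentclass[pra,twocolumn,10pt]{revtex4-2}
\usepackage{amsmath,amssymb,amsthm,times}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\xx}{\mathsf{x}}
\newcommand{\yy}{\mathsf{y}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}

\begin{document}

\title{Optimal quantum algorithm for zero-variance eigenstates of non-Hermitian systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An eigenstate of a non-Hermitian Hamiltonian $H$ and its complex energy $E$ form a zero of the variance $\langle(H-E)^\dagger(H-E)\rangle$. Variational minimization of this cost has no convergence guarantee, while existing rigorous eigensolvers need a good trial state or assumptions on the spectrum. Here, we determine the quantum query complexity of bringing the cost below $\epsilon^2$ for an arbitrary block-encoded $H$. It is $\Theta(\epsilon^{-3/2}/\sqrt{\ln(1/\epsilon)})$. The algorithm returns an energy together with a right and a left approximate eigenstate. It needs no trial state, gap, diagonalizability or condition number, and its query count does not depend on the dimension. The matching lower bound holds for one-way hopping chains on $O(\log(1/\epsilon))$ qubits whose spectrum is known in advance. Therefore, the Heisenberg scaling $1/\epsilon$ of the Hermitian problem cannot be attained for general non-Hermitian eigenstates.
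\end{abstract}

\maketitle

\section{Introduction}

Non-Hermitian Hamiltonians describe systems with gain, loss or postselection, and they give rise to exceptional points and skin effects~\cite{AGU}. Their energies are complex and their eigenstates need not be orthogonal or complete. Neither energy minimization nor ordinary phase estimation applies to them directly. Xie, Xue and Zhang~\cite{XXZ} proposed to minimize $\langle(H-E)^\dagger(H-E)\rangle$ over both a variational state and a complex parameter $E$. They supported the method by simulations of small systems, but gave no bound on the work needed to make the cost small.

Rigorous quantum algorithms have since been found under additional assumptions. Low and Su~\cite{LS} prepare eigenstates for real spectra from a state that overlaps the target. For complex spectra, Zhang \emph{et al.}~\cite{ZZHY} and Lin and Shang~\cite{LinShang} test the smallest singular value of $H-E$ on a grid. Their costs grow with the Jordan condition number and with the inverse overlap of a supplied state. Zhang, Wu and Yuan~\cite{ZWY} reach Heisenberg scaling for eigenvalues when the initial state is sparse in the eigenbasis. Dalzell and Su~\cite{DS} prepare eigenstates by oblique projection, given a gap and a spectral-set condition. Closest to our setting, Yang \emph{et al.}~\cite{YLWL} prepare the lowest singular vector of $H-E$ by dissipation. They prove convergence for a Hatano--Nelson model at $E=0$ and describe the general protocol as heuristic. None of these results gives an efficient guarantee for every $H$.

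Here, we show that the cost function of Ref.~\cite{XXZ} can be made small efficiently for every $H$, and we find the optimal number of queries up to a constant factor. The upper bound rests on a new inequality that limits how many singular values of $H-E$ can lie just above a threshold, compared with the number below it. The lower bound comes from a lattice model that saturates this inequality. As far as we know, both bounds are new. All results are analytical.

The paper proceeds as follows. Section~\ref{sec:alg} states the results and constructs the algorithm. Section~\ref{sec:lower} proves that it is optimal, and Sec.~\ref{sec:concl} concludes. The appendices prove the singular value inequality and treat a chosen window of the spectrum.

\section{Exploring the zero-variance principle in non-Hermitian systems}\label{sec:alg}

We first define the task and state the two theorems. We then describe the eigensolver and its amplification strategy, and finally verify that it gives both right and left eigenstates. Throughout, $C$ and $c$ denote positive absolute constants that may change from line to line.

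\subsection{Motivation}

Let $H$ be a $d\times d$ matrix, with $d$ a power of two and $\|H\|\le1$. It is given by a block encoding, that is, a unitary $U$ with $(\langle0|\otimes I)U(|0\rangle\otimes I)=H$. A query is one use of $U$ or $U^\dagger$, possibly controlled. For example, a sum of Pauli strings $\sum_jc_jP_j$ has an efficient block encoding after division by $\sum_j|c_j|$~\cite{GSLW}. The cost functions of Ref.~\cite{XXZ} for right and left eigenstates are
\begin{align}
\cL(\rho,E)&=\Tr[\rho\,(H-E)^\dagger(H-E)],\\
\cL'(\rho,E)&=\Tr[\rho\,(H-E)(H-E)^\dagger].
\end{align}

An algorithm solves the \emph{$\epsilon$-eigenpair problem} if it outputs a number $E\in\mathbb C$ and a quantum register with the following property. With probability at least $2/3$ over its measurement outcomes, the conditional state $\rho$ of the register satisfies $\cL(\rho,E)\le\epsilon^2$.

This is the usual backward-error criterion. A pure state $\psi$ that meets it is an exact eigenstate of $H-(H-E)|\psi\rangle\langle\psi|$, which is within $\epsilon$ of $H$. If $H$ is diagonalizable with eigenvector condition number $\kappa$, then $E$ is within $\kappa\epsilon$ of an eigenvalue~\cite{TE}. The algorithm is free to choose $E$. Some such freedom is needed, since testing whether a prescribed $E$ admits a state of small cost is QMA-complete~\cite{YLWL}.

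\begin{theorem}\label{thm:upper}
For all sufficiently small $\epsilon$ there is a quantum algorithm that makes
\begin{equation}
O\!\left(\frac{\epsilon^{-3/2}}{\sqrt{\ln(1/\epsilon)}}\right)
\end{equation}
queries and, for every $H$, outputs with probability at least $2/3$ a number $E$ and states $\rho^r,\rho^l$ such that $\cL(\rho^r,E)\le\epsilon^2$ and $\cL'(\rho^l,E)\le\epsilon^2$. The implied constant is absolute.
\end{theorem}

\begin{theorem}\label{thm:lower}
Every quantum algorithm for the $\epsilon$-eigenpair problem makes $\Omega(\epsilon^{-3/2}/\sqrt{\ln(1/\epsilon)})$ queries in the worst case. This holds even if $H$ is promised to be nilpotent and to act on $O(\log(1/\epsilon))$ qubits.
\end{theorem}

For Hermitian $H$, phase estimation on any initial state solves the problem with about $1/\epsilon$ queries. Theorem~\ref{thm:lower} rules this out in general, even when the only eigenvalue is known to be zero.

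\subsection{Quantum eigensolver}

Let $\sigma_j(z)$ be the singular values of $H-z$. They are $1$-Lipschitz in $z$, and $(H-z)^\dagger$ has the same ones. For $\eta>0$ define a sharp and a soft count,
\begin{align}
n_\eta(z)&=\frac1d\,\#\{j:\sigma_j(z)\le\eta\},\\
m_\eta(z)&=\frac1d\sum_{j}\min\{1,\eta/\sigma_j(z)\}^{3/2}.
\end{align}

Suppose that we pick $E$ at random and start from the maximally mixed state. Appendix~\ref{app:count} shows that $\int n_\eta\,d^2z\ge c\eta^2$, so the cost is small with probability at least of order $\eta^2$. Testing for this takes about $1/\eta$ queries, and plain amplitude amplification therefore needs about $\eta^{-2}$ in total. To do better, we reject large singular values early with cheap tests. This helps only if few singular values lie moderately above $\eta$. The next lemma guarantees that for every matrix.

\begin{lemma}\label{lem:count}
Let $\eta$ be sufficiently small and $L=\frac1{25}\ln(1/\eta)$. For every $H$,
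\begin{equation}\label{eq:count}
\int_{|z|\le2}\!e^{L\re z}\,m_\eta(z)\,d^2z\le\frac{C}{\eta L}\int e^{L\re z}\,n_\eta(z)\,d^2z .
\end{equation}
\end{lemma}

The proof is in Appendix~\ref{app:count}. The weight $e^{L\re z}$ is what produces the factor $1/L$, and hence the logarithm in Theorem~\ref{thm:upper}.

Put $\eta=\epsilon/20$. Let $\Lambda$ be the set of points of $\eta(\mathbb Z+i\mathbb Z)$ with $|\re E|,|\im E|\le5/4$, and let $p_E\propto e^{L\re E}$ be a probability distribution on $\Lambda$. Define
\begin{align}
|\Xi\rangle&=\sum_{E\in\Lambda}\sqrt{p_E}\,|E\rangle\otimes\frac1{\sqrt d}\sum_{i=1}^d|i\rangle|i\rangle,\label{eq:Xi}\\
X&=\sum_{E\in\Lambda}|E\rangle\langle E|\otimes\frac{H-E}{3}.\label{eq:X}
\end{align}
The last register of $\Xi$ is a reference on which $X$ does not act, as in Ref.~\cite{PW}. Since $|E|\le2$, a linear combination of unitaries block-encodes $X$ with one query. The algorithm has three parts.
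\begin{enumerate}
\item Prepare $\Xi$ and filter it onto the small singular values of $X$, using Lemma~\ref{lem:filter} below.
\item Measure $E$, and keep the system register as $\rho^r$.
\item With this $E$, filter a fresh maximally entangled state onto the small singular values of $(H-E)^\dagger/3$. Keep the system register as $\rho^l$.
\end{enumerate}
Apart from the queries, the circuit consists of the preparation of $\Xi$, arithmetic, rotations and reflections. The number of these gates per query is polynomial in the number of qubits and in $\log(1/\epsilon)$.

\subsection{Amplification strategy}

The filter works in two steps. The first is a form of Ambainis's variable-time amplitude amplification~\cite{VTAA}. The second interleaves amplification with error reduction, following H{\o}yer, Mosca and de Wolf~\cite{HMW}. That idea was recently applied to gapped ground states in Ref.~\cite{JSWW}. We give a full proof because we have no gap and cannot afford to lose a logarithm.

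\begin{lemma}\label{lem:filter}
Let $X$ be block-encoded, and let $\Xi$ be a state that is prepared without queries. Let $\mu$ be the distribution of the observable $\sigma=(X^\dagger X)^{1/2}$ in $\Xi$. Suppose that known numbers $0<\tau\le1/4$ and $\Gamma\ge1$ satisfy
\begin{equation}\label{eq:hyp}
\int\min\{1,\tau/\sigma\}^{3/2}d\mu\le\Gamma\mu_0,\qquad\mu_0=\mu([0,\tau]).
\end{equation}
Then a procedure with
\begin{equation}\label{eq:cost}
O\big(\tau^{-1}[\Gamma^{1/2}+\Gamma^{1/3}\ln(\Gamma/\tau)]\big)
\end{equation}
queries announces success with probability at least $0.99$. On success its output is proportional to $\phi(\sigma)\Xi$, where the function $\phi$ depends on the measurement record, $|\phi|\le1$, and $\phi\ge1/5$ on $[0,\tau]$. The normalized output has weight at most $\tau^3$ on $\sigma>3\tau$.
\end{lemma}

We use two standard tools.

\emph{Filters}~\cite{GSLW}. If $\phi$ is a real even polynomial bounded by $1$ on $[-1,1]$, then $\phi(\sigma)$ can be block-encoded with $O(\deg\phi)$ queries. For $0<a<b<1$ and $0<\delta<1/2$, there is such a polynomial of degree $O(\ln(1/\delta)/(b-a))$ that is at least $1-\delta$ on $[0,a]$ and at most $\delta$ in modulus on $[b,1]$. We call it an $(a,b,\delta)$-filter. Each filter uses fresh ancillas, and the \emph{flagged} part of a state is the part in which all filters have succeeded.

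\emph{Amplification by an integer $g$}~\cite{BBHT}. Suppose that the flagged part of a circuit's output has norm $\sin\theta$. With at most $4g$ calls to the circuit and its inverse, this norm can be made at least $\min\{g\sin\theta,1/2\}$. The normalized flagged state is unchanged, up to an unentangled ancilla. To see this, apply a number of Grover iterations chosen in uniform superposition from $\{0,\dots,2g-1\}$. The flag probability becomes
\begin{equation}
\frac1{2g}\sum_{l=0}^{2g-1}\sin^2(2l+1)\theta=\frac12-\frac{\sin8g\theta}{8g\sin2\theta}.
\end{equation}
This is at least $1/4$ if $2g\sin2\theta\ge1$. Otherwise $\theta$ is within $\pi/8g$ of $\pi/2$ or of $0$. In the first case the right side is at least $1/2$. In the second, $\sin y\ge2y/\pi$ shows that the left side is at least $g^2\theta^2$.

\begin{proof}[Proof of Lemma~\ref{lem:filter}]
\emph{First step.} Set $g=2^9$ and $b=2^{12}$, so that $b^{3/2}=g^2$ and $4g=b/2$. Let $J$ be the least integer with $b^J\tau\ge1$. For $1\le j<J$, choose an odd integer $q_j$ between $1/(b^j\tau)$ and $3/(b^j\tau)$, and define the even polynomial
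\begin{equation}
\phi_j(\sigma)=\frac{\sin(q_j\arcsin\sigma)}{q_j\sigma}.
\end{equation}
It satisfies $|\phi_j|\le\min\{1,b^j\tau/\sigma\}$ on $[0,1]$ and $\phi_j\ge1-5b^{-2j}$ on $[0,\tau]$. Let $\Phi_j=\prod_{i=j}^{J-1}\phi_i$, with $\Phi_J=1$. Then $\Phi_j\ge1/2$ on $[0,\tau]$, and $\Phi_j^2\le g^{2j}\min\{1,\tau/\sigma\}^{3/2}$. By Eq.~\eqref{eq:hyp},
\begin{equation}\label{eq:Phi}
\|\Phi_j(\sigma)\Xi\|\le g^j\sqrt{\Gamma\mu_0}\qquad(1\le j\le J).
\end{equation}

Let the circuit $A_J$ prepare $\Xi$. Let $A_j$ be the amplification by $g$ of the circuit ``$A_{j+1}$ followed by $\phi_j$''. The flagged part of its output is $\alpha_j\Phi_j(\sigma)\Xi$, where $\alpha_J=1$ and
\begin{equation}
\alpha_j\ge\min\Big\{g\alpha_{j+1},\ \frac1{2\|\Phi_j(\sigma)\Xi\|}\Big\}.
\end{equation}
Downward induction with Eq.~\eqref{eq:Phi} gives $\alpha_j\ge1/(2g^j\sqrt{\Gamma\mu_0})$. So in the output of $A_1$, the flagged part with $\sigma\le\tau$ has norm at least
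\begin{equation}\label{eq:step1}
\tfrac12\alpha_1\sqrt{\mu_0}\ge\frac1{4g\sqrt\Gamma}.
\end{equation}
The query counts obey $T_j\le\frac b2[T_{j+1}+C/(b^j\tau)]$ with $T_J=0$. Hence $T_1=O(1/\tau)$.

\emph{Second step.} Put $\delta_l=2^{-l}/100$. Let $B_0$ be $A_1$ followed by a $(\tau,2\tau,\delta_0)$-filter. For $l\ge1$, let $B_l$ be $B_{l-1}$ with one Grover iteration, which takes three calls in all, followed by a $(\tau,2\tau,\delta_l)$-filter. Then $B_l$ makes $O(3^l/\tau)$ queries.

Let $a_l$ be the norm of the flagged part of its output. Let $v_l$ and $w_l$ be the norms of the flagged parts with $\sigma\le\tau$ and $\sigma\le2\tau$. Then
\begin{equation}
a_l^2\le w_l^2+\delta_l^2,\qquad v_{l+1}\ge(1-\delta_{l+1})\,|3-4a_l^2|\,v_l .
\end{equation}
Let $K$ be the least integer with $3^K\ge8g\sqrt\Gamma$. We claim that $w_l\ge2^{l-K}/10$ for some $l\le K$. If not, then $\sum_{l\le K}a_l^2<0.014$, while $\sum_l\delta_l\le0.02$. Equation~\eqref{eq:step1} would then give $v_K\ge0.9\cdot3^K/(4g\sqrt\Gamma)>1$, which is impossible.

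For each $l=0,\dots,K$, follow $B_l$ by a $(2\tau,3\tau,\delta)$-filter with $\delta=\tau^3/(5\sqrt\Gamma)$. Amplify by $10\cdot2^{K-l}$ and measure the flag. Try each $l$ twenty times, and stop at the first success. For the value of $l$ in the claim, each trial succeeds with probability at least $1/4$. The failure probability is thus at most $(3/4)^{20}<0.01$. The number of queries is at most
\begin{equation}
\frac C\tau\sum_{l=0}^K2^{K-l}\big[3^l+\ln(\Gamma/\tau)\big].
\end{equation}
This gives Eq.~\eqref{eq:cost}, because $2^K=O(\Gamma^{1/3})$.

The function $\phi$ is the product of the filters in the successful trial. It is at least $\frac12\cdot0.98\cdot\frac12\ge\frac15$ on $[0,\tau]$, so $\|\phi(\sigma)\Xi\|^2\ge\mu_0/25$. Equation~\eqref{eq:hyp} and $\sigma\le1$ imply $\Gamma\mu_0\ge\tau^{3/2}$. The weight on $\sigma>3\tau$ is therefore at most $25\delta^2/\mu_0\le\tau^3$.
\end{proof}

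\subsection{Right and left eigenstates}\label{sec:lr}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Consider the squares of side $\eta$ centered at the points of $\Lambda$. They lie in $|z|\le2$, and they cover the disk $|z|\le1+\eta$, which contains the support of $n_\eta$. If $z$ is in the square around $E$, the Lipschitz property gives
\begin{equation}\label{eq:grid}
n_\eta(z)\le n_{2\eta}(E),\qquad m_{2\eta}(E)\le3^{3/2}m_\eta(z).
\end{equation}
The weight $e^{L\re z}$ varies by a bounded factor on each square. Lemma~\ref{lem:count} therefore yields
\begin{equation}\label{eq:disc}
\sum_Ep_E\,m_{2\eta}(E)\le\Gamma\sum_Ep_E\,n_{2\eta}(E),\qquad\Gamma=\frac C{\eta L}.
\end{equation}
This is Eq.~\eqref{eq:hyp} for the state \eqref{eq:Xi} and the matrix \eqref{eq:X}, with $\tau=2\eta/3$ and $\mu_0=\sum_Ep_En_{2\eta}(E)$.

Apply Lemma~\ref{lem:filter} and measure $E$. By Markov's inequality, except with probability $\tau$, the conditional state has weight at most $\tau^2$ on $\sigma>3\tau$. In that case
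\begin{equation}
\cL(\rho^r,E)=9\langle\sigma^2\rangle\le90\tau^2=40\eta^2\le\epsilon^2 .
\end{equation}

For the left eigenstate, call $E$ \emph{bad} if $m_{6\eta}(E)>C_1\Gamma n_{6\eta}(E)$, where $C_1=15000$. Since $m_{6\eta}\le6m_{2\eta}$, Eq.~\eqref{eq:disc} gives
\begin{equation}
\sum_{E\text{ bad}}p_E\,n_{6\eta}(E)\le\frac{6\mu_0}{C_1}.
\end{equation}
The left side is the probability in $\Xi$ that $E$ is bad and $\sigma\le3\tau$. Filtering multiplies the probability of any such event by at most $25/\mu_0$. So the measured $E$ is bad with probability at most $0.01+\tau^3$.

If $E$ is not bad, Eq.~\eqref{eq:hyp} holds for $(H-E)^\dagger/3$ and the maximally entangled state, with threshold $2\eta$ and constant $C_1\Gamma$. A second use of Lemma~\ref{lem:filter} gives $\rho^l$ with $\cL'(\rho^l,E)\le90(2\eta)^2\le\epsilon^2$.

The total failure probability is at most $0.03+\tau+\tau^3<1/3$. By Eq.~\eqref{eq:cost}, both filters use $O(\sqrt\Gamma/\eta)=O(\eta^{-3/2}L^{-1/2})$ queries.
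\end{proof}

\section{Optimality results}\label{sec:lower}

We now construct Hamiltonians on which no algorithm is faster. They are unions of open one-way chains, cut into segments that are joined by weak links. Every state of small cost has weight near the end of a chain. However, a true end looks like a weak link unless many queries are spent on it.

\subsection{The lattice model}

Let $k$ be the largest power of $4$ with $k\le1/(100\epsilon)$, and assume that $k$ is large. Put $h=20\ln k/k$ and $N=k^{43}$. Choose integers $N_0,\dots,N_{k-1}$ with sum $N$ and
\begin{equation}\label{eq:levels}
1+h\le N_j/N_{j+1}\le1+3h .
\end{equation}
They can be obtained by rounding a geometric sequence with successive ratios $1+2h$ and sum $N$, since its smallest term is at least $Nk^{-1}e^{-2hk}=k^2$.

An \emph{instance} $\xx$ assigns a level to each of $N$ labels, with $N_j$ labels at level $j$. It also specifies, for each $j<k-1$, an injection from level $j+1$ to level $j$, which gives each label its \emph{predecessor}. The labels are thereby divided into paths that start at level $0$. The last label of a path is called \emph{terminal}.

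Each label carries a segment of $k$ sites, so $d=Nk=k^{44}$. Along a path, give site $i\in\{1,\dots,k\}$ of the label at level $j$ the index $t=jk+i$. Set
\begin{equation}
D_i=\min\{1,2^{i-1}/\sqrt k\}\cdot\max\{1,2^{i-k}\sqrt k\},
\end{equation}
and extend $D$ with period $k$. Within a segment, $D$ doubles from $k^{-1/2}$ up to $1$, stays constant, and then doubles up to $k^{1/2}$. In particular,
\begin{equation}\label{eq:D}
\sum_{i=1}^kD_i^{2}\le\frac73k,\qquad\sum_{i=1}^kD_i^{-2}\le\frac73k .
\end{equation}
On a path with $M$ sites the Hamiltonian is
\begin{equation}
\sum_{t=1}^{M-1}w_t|t+1\rangle\langle t|,\quad w_t=r_t\frac{D_{t+1}}{D_t},\quad r_t=\frac{e^{t/k^2}}6 .
\end{equation}
Let $H_\xx$ be the direct sum over the paths. Each summand is a one-way Hatano--Nelson chain~\cite{HN} with slowly increasing hopping $r_t$, transformed by the imaginary gauge $D$. The matrix $H_\xx$ is nilpotent, and $\|H_\xx\|\le e/3<1$. The links between segments have strength $r_t/k\le1/(2k)$.

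For a set $S$ of labels, let $\Pi_S$ project onto their sites. Write $\Pi_{\rm end}$ for the projector onto the terminal labels.

\begin{lemma}\label{lem:chain}
For every $E\in\mathbb C$ and every vector $\psi$,
\begin{equation}
\|\psi\|^2\le70^2\big(k^2\|(H_\xx-E)\psi\|^2+\|\Pi_{\rm end}\psi\|^2\big).
\end{equation}
\end{lemma}

\begin{proof}
It suffices to treat one path. Put $\psi_0=\psi_{M+1}=0$ and $f_t=w_{t-1}\psi_{t-1}-E\psi_t$ for $1\le t\le M+1$. The first $M$ entries of $f$ form $(H_\xx-E)\psi$, and $|f_{M+1}|\le|\psi_M|/k$. So it is enough to show that $\|\psi\|\le70k\|f\|$.

The vectors $\tilde\psi_t=\psi_t/D_t$ and $\tilde f_t=f_t/D_t$ obey $\tilde f_t=r_{t-1}\tilde\psi_{t-1}-E\tilde\psi_t$. Solving this recursion from either end gives
\begin{equation}
\tilde\psi_t=-\sum_{u\le t}\frac{\tilde f_u}{E}\prod_{v=u}^{t-1}\frac{r_v}{E}
=\sum_{u>t}\frac{\tilde f_u}{r_t}\prod_{v=t+1}^{u-1}\frac{E}{r_v}.
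\end{equation}
We use the first form if $|E|\ge r_t$ and the second otherwise. In both cases the factor with index $v$ has modulus at most $e^{-|t-v|/k^2}$. Hence
\begin{equation}
|\tilde\psi_t|\le6\sum_ue^{-|t-u|(|t-u|-1)/2k^2}\,|\tilde f_u| .
\end{equation}

Count site $M+1$ as an extra segment. If $t$ and $u$ lie in segments $j$ and $j'$, the exponential is at most $c_{j-j'}$, where $c_0=1$ and $c_l=e^{-(|l|-1)^2/2}$ for $l\ne0$. Write $\psi^{(j)}$ and $f^{(j)}$ for the restrictions to segment $j$. The Cauchy--Schwarz inequality and Eq.~\eqref{eq:D} give
\begin{equation}
\|\psi^{(j)}\|\le6\cdot\frac73k\sum_{j'}c_{j-j'}\|f^{(j')}\| .
\end{equation}
Since $\sum_lc_l\le5$, Young's inequality gives $\|\psi\|\le70k\|f\|$.
\end{proof}

The lemma is an operator inequality, so it applies to mixed states. Since $k\epsilon\le1/100$, it shows that
\begin{equation}\label{eq:end}
\cL(\rho,E)\le\epsilon^2\quad\Longrightarrow\quad\Tr(\rho\,\Pi_{\rm end})\ge10^{-4}.
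\end{equation}

\subsection{Performance limit of quantum algorithms}

It remains to show that terminal labels are hard to find. We use the hybrid and adversary methods~\cite{BBBV,Amb}, with two different pairings of instances.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Take the block encoding
\begin{equation}
U_\xx=\begin{pmatrix}H_\xx&\sqrt{I-H_\xx H_\xx^\dagger}\\[2pt]\sqrt{I-H_\xx^\dagger H_\xx}&-H_\xx^\dagger\end{pmatrix}.
\end{equation}
Both square roots are diagonal. Let $W_\xx$ be the part of $H_\xx$ that consists of the links between segments. Then
\begin{equation}\label{eq:split}
U_\xx=\Delta_\xx+\big[W_\xx\oplus(-W_\xx^\dagger)\big]+R_\xx .
\end{equation}
Here $\Delta_\xx$ is the same block encoding with those links removed, so it depends only on the levels of the labels. Both $\Delta_\xx$ and $R_\xx$ preserve the label. Moreover, $\|W_\xx\|\le1/(2k)$ and $\|R_\xx\|\le k^{-2}$.

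Let $\xx$ be a uniformly random instance. Consider a purified algorithm with $T$ queries and final state $\Psi_\xx$. By Eq.~\eqref{eq:end}, a correct algorithm has
\begin{equation}\label{eq:succ}
\EE\|\Pi_{{\rm end}(\xx)}\Psi_\xx\|^2\ge\tfrac23\cdot10^{-4},
\end{equation}
where the projector acts on the output register.

Let $\yy$ be a second random instance, correlated with $\xx$, and put $Z=U_\yy-U_\xx$. One query changes the overlap of the two runs by $\langle\varphi_\xx|Z|\psi_\yy\rangle$. Here $\varphi_\xx$ is the state just after the query in the run on $\xx$, and $\psi_\yy$ is the state just before it in the run on $\yy$. Suppose that
\begin{equation}\label{eq:beta}
\EE|\langle\varphi_\xx|Z|\psi_\yy\rangle|\le\beta
\end{equation}
whenever $\varphi_\xx$ and $\psi_\yy$ are unit vectors that depend only on $\xx$ and on $\yy$, respectively. Then $\EE\|\Psi_\xx-\Psi_\yy\|^2\le2T\beta$. The estimates below are unchanged if $Z$ is replaced by $Z^\dagger$ or given a control, so they cover all types of query.

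Call a random set $S$ of labels \emph{$p$-sparse given $\xx$} if, conditional on $\xx$, it contains each label with probability at most $p$. Such a set satisfies $\EE\|\Pi_S\varphi_\xx\|^2\le p$. If $S$ is $p$-sparse given $\yy$, the triangle inequality therefore gives
\begin{equation}\label{eq:miss}
\EE\|\Pi_S\Psi_\xx\|^2\le4T\beta+2p .
\end{equation}

\emph{Terminal labels below the top level.} For each $j<k-1$, choose a uniformly random injection from the terminal labels of level $j$ into level $j+1$. By Eq.~\eqref{eq:levels}, there are $N_j-N_{j+1}\le3hN_{j+1}$ such labels. Let $S$ be the union of the images. Form $\yy$ by making each of these terminal labels the predecessor of its image. The former predecessors of $S$ are then exactly the terminal labels of $\yy$ below the top level.

Mapping each former predecessor to its former successor gives the injections that turn $\yy$ back into $\xx$. The operation is thus an involution on the pairs of an instance and a choice of injections, and all such pairs are equally likely. So $(\xx,\yy,S)$ and $(\yy,\xx,S)$ have the same law. Given $\xx$, both $S$ and its set of predecessors are $3h$-sparse. By symmetry, given $\yy$, both $S$ and the terminal labels of $\xx$ below the top level are $3h$-sparse.

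Levels are unchanged, so $\Delta_\yy=\Delta_\xx$. Also $W_\yy-W_\xx=\Pi_S(W_\yy-W_\xx)$, and this operator has norm at most $1/k$. By Eq.~\eqref{eq:split},
\begin{equation}
|\langle\varphi_\xx|Z|\psi_\yy\rangle|\le\frac{\|\Pi_S\varphi_\xx\|+\|\Pi_S\psi_\yy\|}{k}+\frac2{k^2}.
\end{equation}
Thus Eq.~\eqref{eq:beta} holds with $\beta=C\sqrt h/k$. By Eq.~\eqref{eq:miss}, the terminal labels below the top level contribute at most $CT\sqrt h/k+6h$ to Eq.~\eqref{eq:succ}.

\emph{Labels at the top level.} Choose $j$ uniformly from $\{k/2,\dots,k-2\}$, and let $A$ be the set of labels above level $j$ in $\xx$. By Eq.~\eqref{eq:levels},
\begin{equation}
|A|/N_0\le k(1+h)^{-k/2}\le ke^{-hk/4}=k^{-4}.
\end{equation}
Choose a uniformly random injection from $A$ into level $0$, with image $B$. Form $\yy$ by exchanging the name of each label in $A$ with that of its image. This is again an involution, and $(\xx,\yy,j,A,B)$ has the same law as $(\yy,\xx,j,B,A)$. Hence $B$ is $k^{-4}$-sparse given $\xx$, and $A$ is $k^{-4}$-sparse given $\yy$.

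In Eq.~\eqref{eq:beta}, remove the component $\Pi_B\varphi_\xx$ from $\varphi_\xx$ and the component $\Pi_A\psi_\yy$ from $\psi_\yy$. Since $\|Z\|\le2$, this changes the expectation by at most $4k^{-2}$. With $Y$ denoting the set of labels outside $A\cup B$, what remains is a matrix element of
\begin{equation}
(\Pi_A+\Pi_Y)\,Z\,(\Pi_B+\Pi_Y).
\end{equation}
The block $\Pi_YZ\Pi_Y$ vanishes because the renaming fixes $Y$. The block $\Pi_AZ\Pi_B$ vanishes because neither instance links $A$ to $B$. The other two blocks contain only links between segments, so each has norm at most $1/k$.

Let $S$ consist of level $j$ together with the successors of $B$ in $\xx$. The latter are also the successors of $A$ in $\yy$. Every label of $Y$ that is linked to $A\cup B$ in either instance lies in $S$. The two remaining blocks therefore contribute at most $(\|\Pi_S\varphi_\xx\|+\|\Pi_S\psi_\yy\|)/k$. Because $j$ and $B$ are random, $S$ is $(3/k)$-sparse given $\xx$, and by symmetry also given $\yy$. Thus Eq.~\eqref{eq:beta} holds with $\beta=Ck^{-3/2}\le C\sqrt h/k$.

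The top level of $\xx$ lies in $A$. By Eq.~\eqref{eq:miss}, it contributes at most $CT\sqrt h/k+2k^{-4}$ to Eq.~\eqref{eq:succ}.

Adding the two contributions gives
\begin{equation}
\tfrac23\cdot10^{-4}\le CT\sqrt h/k+6h+2k^{-4}.
\end{equation}
For large $k$ this forces $T\ge ck/\sqrt h$, which is of order $k^{3/2}/\sqrt{\ln k}$. Since $k=\Theta(1/\epsilon)$, the theorem follows.
\end{proof}

\section{Conclusion}\label{sec:concl}

We have shown that bringing the non-Hermitian energy variance below $\epsilon^2$ takes $\Theta(\epsilon^{-3/2}/\sqrt{\ln(1/\epsilon)})$ queries in the worst case. The algorithm applies to every Hamiltonian, including those at exceptional points of any order, and it yields right and left approximate eigenstates at a common energy. The lower bound applies to every method that accesses $H$ through a block encoding, variational or not.

The algorithm uses long coherent circuits, so it is suited to fault-tolerant rather than near-term devices. It guarantees a small residual, which for a strongly non-normal $H$ need not mean closeness to an exact eigenvector. It also does not select a prescribed level such as the ground state. Appendix~\ref{app:scan} shows how to reach a chosen cluster of eigenvalues at a higher cost, and we leave the optimal cost of that task open.

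\appendix

\section{Counting small singular values}\label{app:count}

We prove Lemma~\ref{lem:count}. The regularized resolvent below is a variant of the one used in the Hermitization of non-Hermitian matrices~\cite{FZ,BSS}. Cutting a Cauchy transform into bounded pieces is in the spirit of Vitushkin's localization~\cite{Vit}.

Write $z=x+iy$ and $\bar\partial=(\partial_x+i\partial_y)/2$. We use the normalized norms $\|A\|_p=(d^{-1}\Tr|A|^p)^{1/p}$. They satisfy $\|A\|_p\le\|A\|$ and
\begin{equation}\label{eq:interp}
\|A\|_{3/2}^{3/2}\le\|A\|^{1/2}\|A\|_1 .
\end{equation}

\subsection{A regularized resolvent}

Fix a smooth real odd function $f$ with $f(s)=1/s$ for $|s|\ge1$. Let $u(z)$ be the lower left block of $f(\mathcal X(z)/\eta)$, where
\begin{equation}
\mathcal X(z)=\begin{pmatrix}0&H-z\\(H-z)^\dagger&0\end{pmatrix}.
\end{equation}
The function $u$ is smooth, and its singular values are $|f(\sigma_j(z)/\eta)|$. Hence
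\begin{equation}\label{eq:ubounds}
\|u\|\le C,\qquad m_\eta\le n_\eta+\|u\|_{3/2}^{3/2}.
\end{equation}
Wherever $n_\eta(z)=0$ we have $u(z)=\eta(H-z)^{-1}$. So $F=\bar\partial u$ is supported in $|z|\le1+\eta$. We claim that
\begin{equation}\label{eq:F}
\|F(z)\|_1\le C\,n_\eta(z)/\eta .
\end{equation}

To prove this, note that $\bar\partial\mathcal X=-\mathcal J$, where $\mathcal J=\left(\begin{smallmatrix}0&0\\I&0\end{smallmatrix}\right)$. Let $\mathcal Y=\bar\partial f(\mathcal X/\eta)$. In an eigenbasis of $\mathcal X$ with eigenvalues $\lambda_a$, the Daleckii--Krein formula~\cite{Bhatia} reads
\begin{equation}
\mathcal Y_{ab}=-\frac{f(\lambda_a/\eta)-f(\lambda_b/\eta)}{\lambda_a-\lambda_b}\,\mathcal J_{ab},
\end{equation}
with the derivative understood when $\lambda_a=\lambda_b$. Let $P$ project onto the eigenvalues with $|\lambda_a|\le\eta$, and let $Q=I-P$. The rank of $P$ is $2dn_\eta(z)$.

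We have $Q\mathcal YQ=\eta\,\mathcal R\mathcal J\mathcal R$, where $\mathcal R$ is the inverse of $\mathcal X$ on the range of $Q$ and zero on that of $P$. As an odd function of $\mathcal X$, the matrix $\mathcal R$ is block off-diagonal. So $\mathcal R\mathcal J\mathcal R$ has only an upper right block, and it does not contribute to $F$.

The remaining terms $P\mathcal Y$ and $Q\mathcal YP$ each have rank at most $2dn_\eta$. The divided differences are bounded by $C/\eta$ and $\|\mathcal J\|=1$, so each has Hilbert--Schmidt norm at most $(C/\eta)\sqrt{2dn_\eta}$. Their trace norms are therefore at most $Cdn_\eta/\eta$, which proves Eq.~\eqref{eq:F}.

Next, let $\Omega$ be a bounded smooth region with $n_\eta=0$ on its boundary, and suppose that it contains $\nu$ eigenvalues, counted with algebraic multiplicity. By Stokes' theorem,
\begin{equation}
\int_\Omega F\,d^2z=\frac\eta{2i}\oint_{\partial\Omega}(H-z)^{-1}dz=-\pi\eta\,P_\Omega ,
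\end{equation}
where $P_\Omega$ is the Riesz projector. Taking the trace and using Eq.~\eqref{eq:F}, we obtain
\begin{equation}\label{eq:flux}
\int_\Omega\|F\|_1\,d^2z\ge\frac{\pi\eta\nu}d,\qquad\int_\Omega n_\eta\,d^2z\ge\frac{c\eta^2\nu}d .
\end{equation}

\subsection{The weighted estimate}

Put $\mathcal I=\int e^{Lx}\|F\|_1\,d^2z$. By Eqs.~\eqref{eq:ubounds} and \eqref{eq:F}, and since $\eta L\le1$, Lemma~\ref{lem:count} follows once we show that
\begin{equation}\label{eq:goal}
\int_{|z|\le2}e^{Lx}\|u\|_{3/2}^{3/2}\,d^2z\le C\,\mathcal I/L .
\end{equation}

We recover $u$ from $F$ with the kernel
\begin{equation}
G(z)=\frac8{\pi z}\int_{3/4}^{7/8}e^{-aLz}\,da .
\end{equation}
It differs from $1/(\pi z)$ by an entire function, so $\bar\partial G$ is the delta function at the origin. Bounding the integral directly, and also evaluating it, gives
\begin{equation}\label{eq:G}
|G(z)|\le\frac{C\gamma(Lx)}{|z|(1+L|z|)},\quad\gamma(s)=\max\{e^{-3s/4},e^{-7s/8}\}.
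\end{equation}
The exponents are chosen to lie strictly between $2/3$ and $1$.

Let $\chi$ be a fixed smooth function that equals $1$ on $|z|\le2$ and vanishes on $|z|\ge3$. Then $\chi u=G*\bar\partial(\chi u)$. On the disk $|z|\le2$ this reads
\begin{equation}
u=G*F+r,\qquad r=G*(u\,\bar\partial\chi).
\end{equation}
On the support of $\bar\partial\chi$ we have $\|u\|\le\eta=e^{-25L}$. By Eq.~\eqref{eq:G}, $\|r\|\le Ce^{-20L}$ on the disk. Equation~\eqref{eq:flux} with $\nu=d$ gives $\mathcal I\ge\pi e^{-27L}$. Therefore
\begin{equation}\label{eq:r}
\int_{|z|\le2}e^{Lx}\|r\|_{3/2}^{3/2}\,d^2z\le Ce^{-28L}\le C\,\mathcal I/L .
\end{equation}

We now cut $G$ into vertical strips. Fix a smooth $\vartheta\ge0$ supported in $[-1,1]$ with $\sum_{j\in\mathbb Z}\vartheta(s-j)=1$, and let $G_j(z)=\vartheta(Lx-j)G(z)$. By Eq.~\eqref{eq:G}, $\int|G_j|\,d^2z\le C\gamma(j)/L$. The distribution $\bar\partial G_j$ is the sum of $\frac L2\vartheta'(Lx-j)G$ and, for $j=0$, a delta function. It is thus a measure of total variation at most $C\gamma(j)$.

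Define
\begin{equation}
u_j=G_j*F=(\bar\partial G_j)*u .
\end{equation}
Integration by parts is justified because $u$ and $F$ are bounded and $G_j$ and $\bar\partial G_j$ have finite mass. The second expression bounds the operator norm of $u_j$. The first bounds its weighted trace norm, since $Lx\le j+1$ on the support of $G_j$. We obtain
\begin{equation}\label{eq:uj}
\|u_j\|\le C\gamma(j),\quad\int e^{Lx}\|u_j\|_1\,d^2z\le C\gamma(j)e^j\,\frac{\mathcal I}L .
\end{equation}
Write $G*F=u_++u_-$, where $u_+=\sum_{j\ge0}u_j$ and $u_-=\sum_{j<0}u_j$. These sums are locally finite because $F$ has compact support.

For $j\ge0$, Eqs.~\eqref{eq:interp} and \eqref{eq:uj} give
\begin{equation}
\Big(\int e^{Lx}\|u_j\|_{3/2}^{3/2}\,d^2z\Big)^{2/3}\le Ce^{-j/12}(\mathcal I/L)^{2/3},
\end{equation}
because $\gamma(j)e^{2j/3}=e^{-j/12}$. By Minkowski's inequality, $u_+$ satisfies the bound in Eq.~\eqref{eq:goal}. Also $\|u_+\|\le C\sum_{j\ge0}\gamma(j)\le C$.

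For $j<0$ we have $\gamma(j)e^j=e^{j/8}$, so Eq.~\eqref{eq:uj} gives $\int e^{Lx}\|u_-\|_1\,d^2z\le C\mathcal I/L$. The operator norm bounds on these terms are not summable. However, $u_-=u-u_+-r$ on the disk, so $\|u_-\|\le C$ there. By Eq.~\eqref{eq:interp}, $u_-$ also satisfies the bound in Eq.~\eqref{eq:goal}.

Together with Eq.~\eqref{eq:r}, this proves Eq.~\eqref{eq:goal} and Lemma~\ref{lem:count}. \qed

\section{Spectrum scanning}\label{app:scan}

Changing the distribution $p_E$ directs the algorithm to a chosen part of the spectrum. Recall that the $\epsilon$-pseudospectrum is the set $\{z:\min_j\sigma_j(z)\le\epsilon\}$.

\begin{corollary}
Let $\nu\ge1$ and a set $\mathcal W\subset\mathbb C$ be given. Suppose that $\mathcal W$ contains a connected component of the $\epsilon$-pseudospectrum with at least $\nu$ eigenvalues. Then the outputs of Theorem~\ref{thm:upper}, with $E\in\mathcal W$, can be obtained using $O(\epsilon^{-2}\sqrt{d/\nu})$ queries.
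\end{corollary}

\begin{proof}
Take $p_E$ uniform on $\Lambda\cap\mathcal W$. Apply Eq.~\eqref{eq:flux} to a smooth neighborhood of the component whose closure meets no other component. It shows that the integral of $n_\eta$ over the component is at least $c\eta^2\nu/d$.

A point of the component with $n_\eta(z)>0$ is joined to its nearest grid point by a segment on which $\min_j\sigma_j\le2\eta\le\epsilon$. That grid point therefore lies in the component, and hence in $\mathcal W$. By Eq.~\eqref{eq:grid} and $|\Lambda|=O(\eta^{-2})$,
\begin{equation}
\sum_Ep_E\,n_{2\eta}(E)\ge c\eta^2\nu/d .
\end{equation}
Since $m_{2\eta}\le1$, the inequality in Eq.~\eqref{eq:disc} holds with $\Gamma=Cd/(\nu\eta^2)$. The rest of Sec.~\ref{sec:lr} applies unchanged and uses $O(\sqrt\Gamma/\eta)$ queries.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AGU} Y. Ashida, Z. Gong, and M. Ueda, Non-Hermitian physics, Adv. Phys. \textbf{69}, 249 (2020).
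\bibitem{XXZ} X.-D. Xie, Z.-Y. Xue, and D.-B. Zhang, Variational quantum algorithms for scanning the complex spectrum of non-Hermitian systems, arXiv:2305.19807.
\bibitem{LS} G. H. Low and Y. Su, Quantum eigenvalue processing, arXiv:2401.06240.
\bibitem{ZZHY} X.-M. Zhang, Y. Zhang, W. He, and X. Yuan, Exponential quantum advantages for practical non-Hermitian eigenproblems, arXiv:2401.12091.
\bibitem{LinShang} H. Lin and Y. Shang, Quantum eigensolver for non-normal matrices via ground state energy estimation, arXiv:2502.18119.
\bibitem{ZWY} Y. Zhang, Y. Wu, and X. Yuan, Heisenberg-limited quantum eigenvalue estimation for non-normal matrices, arXiv:2510.19651.
\bibitem{DS} A. M. Dalzell and Y. Su, Quantum oblique eigenprojection, arXiv:2609.40254.
\bibitem{YLWL} G. Yang, J. Leng, X. Wu, and L. Lin, Quantum estimation of non-Hermitian pseudospectra, arXiv:2603.16214.
\bibitem{GSLW} A. Gily\'en, Y. Su, G. H. Low, and N. Wiebe, Quantum singular value transformation and beyond, Proc. STOC 2019, arXiv:1806.01838.
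\bibitem{TE} L. N. Trefethen and M. Embree, \emph{Spectra and Pseudospectra} (Princeton University Press, 2005).
\bibitem{PW} D. Poulin and P. Wocjan, Sampling from the thermal quantum Gibbs state and evaluating partition functions with a quantum computer, Phys. Rev. Lett. \textbf{103}, 220502 (2009).
\bibitem{VTAA} A. Ambainis, Variable time amplitude amplification and quantum algorithms for linear algebra problems, Proc. STACS 2012.
\bibitem{HMW} P. H{\o}yer, M. Mosca, and R. de Wolf, Quantum search on bounded-error inputs, Proc. ICALP 2003.
\bibitem{JSWW} S. Jeffery, R. D. Somma, F. Witteveen, and R. de Wolf, Optimal ground-state preparation with a guiding state, arXiv:2609.38091.
\bibitem{BBHT} M. Boyer, G. Brassard, P. H{\o}yer, and A. Tapp, Tight bounds on quantum searching, Fortschr. Phys. \textbf{46}, 493 (1998).
\bibitem{HN} N. Hatano and D. R. Nelson, Localization transitions in non-Hermitian quantum mechanics, Phys. Rev. Lett. \textbf{77}, 570 (1996).
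\bibitem{BBBV} C. H. Bennett, E. Bernstein, G. Brassard, and U. Vazirani, Strengths and weaknesses of quantum computing, SIAM J. Comput. \textbf{26}, 1510 (1997).
\bibitem{Amb} A. Ambainis, Quantum lower bounds by quantum arguments, J. Comput. Syst. Sci. \textbf{64}, 750 (2002).
\bibitem{FZ} J. Feinberg and A. Zee, Non-Hermitian random matrix theory: method of Hermitian reduction, Nucl. Phys. B \textbf{504}, 579 (1997).
\bibitem{BSS} S. Belinschi, P. \'Sniady, and R. Speicher, Eigenvalues of non-Hermitian random matrices and Brown measure of non-normal operators, arXiv:1506.02017.
\bibitem{Vit} A. G. Vitushkin, The analytic capacity of sets in problems of approximation theory, Russ. Math. Surv. \textbf{22}(6), 139 (1967).
\bibitem{Bhatia} R. Bhatia, \emph{Matrix Analysis} (Springer, 1997), Sec.~V.3.
\end{thebibliography}

\end{document}
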